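\documentclass[twoside,reqno]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fl}{\mathfrak l}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\RG}{R\Gamma}
\newcommand{\LL}{\mathbf L}
\newcommand{\MUP}{\mathit{MUP}}
\newcommand{\ra}{\rightarrow}
\newcommand{\dfn}[1]{\textbf{\mathversion{bold}#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}
\newenvironment{roenumerate}{\begin{enumerate}[\upshape (i)]}{\end{enumerate}}

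\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{defn}[equation]{Definition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title{Chromatic phantom classes and the rational fracture cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 55P42; Secondary 55P60, 14G45}

\keywords{Chromatic phantom map, chromatic splitting conjecture, fracture cube,
Drinfeld space, Bruhat--Tits building}

\begin{abstract}
In the first part, we find the $1$-phantom homotopy classes of the
$E(n)$-local sphere, for every $n\geq 1$ and every prime. They form a sum of
$3^{n-1}$ copies of $\Q/\Z_{(p)}$ in explicit degrees, where the chromatic
splitting conjecture predicted $2^n-1$. This follows from a description of the
rational homotopy of all the iterated localizations
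$L_{K(m_1)}\cdots L_{K(m_r)}S^0$ and of the maps between them. In the second
part, we establish that description: the rationalized chromatic fracture cube
of the sphere is the cube of continuous cochains on the parabolic subgroups of
the groups $\GL_n(\Z_p)$.
\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

Throughout, spectra are localized at a fixed prime $p$, and $L_n$ is
localization with respect to $E(n)$. Christensen and Hovey~\cite{CH} call a map
$X\ra Y$ \dfn{$n$-phantom} if it is annihilated by every map to $X$ from a
finite spectrum of type at least $n$. A homotopy class is $1$-phantom exactly
when it is divisible by all powers of $p$. Christensen and Hovey expected the
$1$-phantom classes in $\pi_*L_nS^0$ to form a sum of copies of $\Q/\Z_{(p)}$,
and they observed that Hopkins' chromatic splitting conjecture~\cite{Ho} would
give $2^n-1$ copies.

Section~\ref{se:classes} determines these classes. Theorem~\ref{th:count} says
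that there are $3^{n-1}$ copies, at every prime, and gives their degrees. The
count depends on how the chromatic layers of the sphere are attached to one
another, and our main result, Theorem~\ref{th:main}, describes all of the
attaching data rationally. For $0<m_1<\dots<m_r$ it gives an equivalence
\[
L_0L_{K(m_1)}\cdots L_{K(m_r)}S^0\simeq C^*(P;\Q_p),
\]
where $P\subseteq \GL_{m_r}(\Z_p)$ is the stabilizer of a flag with ranks
$m_1,\dots,m_r$. The equivalence is natural in the set of heights. It follows
that the chromatic splitting conjecture gives the correct rational homotopy
groups for every $L_{K(m)}L_{K(n)}S^0$, but the wrong maps between them for
every $n\geq 3$.

The case $r=1$ is the theorem of Barthel, Schlank, Stapleton and
Weinstein~\cite{BSSW} on the rationalization of the $K(n)$-local sphere. Heights
at most two are understood through the calculations in~\cite{SY,GHM,BGH}. More
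recently, Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou~\cite{BMR}
have studied $L_{K(n-1)}L_{K(n)}S^0$ integrally, using $p$-adic geometry. A
preprint of OpenAI~\cite{OA1} finds a rational obstruction to the strong form of
the splitting conjecture at height three for $p\geq5$. That obstruction is a
special case of Corollary~\ref{co:split}. To our knowledge, the rational
homotopy of the iterated localizations was not known in general, and the
$1$-phantom classes were not known at any height above two.

Section~\ref{se:cube} proves Theorem~\ref{th:main} and assumes some familiarity
with perfectoid spaces. From~\cite{BSSW} we take the idea of passing to
pro-\'etale cohomology, at the price of one exterior generator and some bounded
torsion, and then moving from Lubin--Tate space to Drinfeld space. There are two
further steps. We show that an iterated localization corresponds to a system of
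neighbourhoods at infinity in the Bruhat--Tits building, and that these have the
equivariant homotopy type of $\GL_n(\Z_p)/P$. We also work on the stack of all
formal groups, where canonical subgroups allow different heights to be compared.

\section{Phantom homotopy classes}\label{se:classes}

\subsection{Iterated localizations}

The letter $J$ will always denote a nonempty finite set
$\{m_1<\dots<m_r\}$ of positive integers. We put $m_0=0$ and
\[
L_J=L_{K(m_1)}\cdots L_{K(m_r)} .
\]
For $J\subseteq J'$, the units of the localizations give a map $L_J\ra L_{J'}$.
The chromatic fracture theorem~\cite{AB} says that
\begin{equation}\label{eq:fracture}
(L_nS^0)^{\wedge}_p\simeq L_{K(1)\vee\dots\vee K(n)}S^0\simeq
\holim_{J\subseteq\{1,\dots,n\}}L_JS^0 .
\end{equation}

Let $P_J\subseteq\GL_{m_r}(\Z_p)$ be the stabilizer of the flag
$\Z_p^{m_1}\subset\dots\subset\Z_p^{m_r}$. For $J\subseteq J'$, restriction to
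$\Z_p^{m_r}$ is a homomorphism $P_{J'}\ra P_J$. We write $C^*(P_J;-)$ for
continuous cochains. We regard cochain complexes as spectra, so that
$\pi_{-s}=H^s$.

\begin{thm}\label{th:main}
There are equivalences of commutative $\Q_p$-algebras
\[
L_0L_JS^0\simeq C^*(P_J;\Q_p),
\]
coherently natural in $J$.
\end{thm}

The proof occupies Section~\ref{se:cube}. Here we work out the consequences. Let
$\fl_J=\prod_i\gl_{m_i-m_{i-1}}(\Q_p)$ be the Lie algebra of the block diagonal
subgroup of $P_J$.

\begin{lemma}\label{le:formal}
Restriction and differentiation give a ring isomorphism
$H^*(P_J;\Q_p)\cong H^*(\fl_J)$. The diagram of complexes
$J\mapsto C^*(P_J;\Q_p)$ is equivalent to the diagram $J\mapsto H^*(\fl_J)$ with
zero differential.
\end{lemma}

\begin{proof}
Let $H$ be a compact $p$-adic Lie group with Lie algebra $\mathfrak h$. Locally
analytic cochains on $H$ map naturally to continuous cochains and to cochains on
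$\mathfrak h$. By Lazard's theorem the first map is a quasi-isomorphism, and the
second identifies the cohomology with $H^*(\mathfrak h)^H$;
see~\cite[V.2]{La} and~\cite{Tam,RR}. The action on $H^*(\mathfrak h)$ is
trivial when $H$ is open in the $\Q_p$-points of a connected algebraic group.

The centre of $\fl_J$ contains an element acting with positive eigenvalues on
the nilradical of the Lie algebra of $P_J$. This element acts trivially on
cohomology, and its weight zero cochains are the cochains on $\fl_J$. So
restriction to the block diagonal subgroup is a quasi-isomorphism, and it is
natural in $J$.

Finally, $\fl_J$ is reductive, so its invariant forms are closed and map
isomorphically to its cohomology. Invariant forms pull back to invariant forms
along any homomorphism of Lie algebras. This gives the second statement.
\end{proof}

Recall that $H^*(\gl_m)$ is the exterior algebra on the invariant forms
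$z_j=\tr(X^{2j-1})$ for $1\leq j\leq m$, and that $z_j=0$ for $j>m$. The
restriction of $z_j$ to $\gl_{m'}\times\gl_{m''}$ is
$z_j\otimes1+1\otimes z_j$. Let $\zeta_j^{(m)}\in\pi_{1-2j}L_0L_{K(m)}S^0$
correspond to $z_j$. We use the same name for its image in $\pi_*L_0L_JS^0$ when
$m\in J$, and we put $\zeta_j^{(0)}=0$. Then
$\zeta_j^{(m_i)}-\zeta_j^{(m_{i-1})}$ is the class $z_j$ of the $i$th block, so
we obtain the following corollary.

\begin{cor}\label{co:ring}
The ring $\pi_*L_0L_JS^0$ is the exterior algebra over $\Q_p$ on the classes
\[
\zeta_j^{(m_i)}-\zeta_j^{(m_{i-1})},\qquad 1\leq i\leq r,\quad
1\leq j\leq m_i-m_{i-1}.
\]
For $j>m_i-m_{i-1}$ we have $\zeta_j^{(m_i)}=\zeta_j^{(m_{i-1})}$. \qed
\end{cor}

This determines every map in the rationalized cube on homotopy groups. Taking
$r=2$ gives the next statement.

\begin{cor}\label{co:split}
\begin{roenumerate}
\item For $0<m<n$, the ring $\pi_*L_0L_{K(m)}L_{K(n)}S^0$ is an exterior algebra
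over $\pi_*L_0L_{K(m)}S^0$ on $\zeta_1^{(n)},\dots,\zeta_{n-m}^{(n)}$.
\item For $n\geq3$, the map $L_0L_{K(n)}S^0\ra L_0L_{K(n-1)}L_{K(n)}S^0$ sends
$\zeta_2^{(n)}$ to the nonzero class $\zeta_2^{(n-1)}$ in degree $-3$. \qed
\end{roenumerate}
\end{cor}

The groups in part~(i) are those predicted by the strong form of the chromatic
splitting conjecture~\cite[Conjecture~4.2]{Ho}. That conjecture also asserts
that $L_{n-1}L_{K(n)}S^0$ is a wedge of $L_{n-1}S^0_p$, $L_{n-1}S^{-1}_p$ and an
$E(n-2)$-local spectrum. If so, the map in part~(ii) would vanish outside
degrees $0$ and $-1$. Hence the strong form fails for every $n\geq3$ and every
prime. For $n=3$ and $p\geq5$ this is the result of~\cite{OA1}. Counterexamples
to the weak form at certain heights are given in~\cite{OA2}.

\subsection{Divisible summands}

Define polynomials $f_n(q)=\sum_kr_{n,k}q^k$ by
\begin{equation}\label{eq:series}
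1+\sum_{n\geq1}f_n(q)x^n=
\Bigl(1-\sum_{m\geq1}q^{2m}x^m\prod_{i=1}^{m-1}(1+q^{2i-1})\Bigr)^{-1}.
\end{equation}
Thus
\[
f_1=q^2,\qquad f_2=2q^4+q^5,\qquad f_3=4q^6+3q^7+q^9+q^{10}.
\]
The exponents in $f_n$ lie between $2n$ and $n^2+1$. At $q=1$ the right side
of~\eqref{eq:series} is $(1-2x)/(1-3x)$, so $f_n(1)=3^{n-1}$.

\begin{thm}\label{th:count}
Let $n\geq1$ and let $k$ be an integer. Then $\pi_{-k}L_nS^0$ is the sum of
$(\Q/\Z_{(p)})^{r_{n,k}}$, a torsion group of bounded exponent, and, when $k=0$,
a copy of $\Z_{(p)}$. The first summand is the group of $1$-phantom classes. In
particular, the $1$-phantom classes in $\pi_*L_nS^0$ form a sum of $3^{n-1}$
copies of $\Q/\Z_{(p)}$.
\end{thm}

We first calculate the rational homotopy of the $p$-completion.

\begin{prop}\label{pr:bar}
For $n\geq1$,
\[
\sum_s q^s\dim_{\Q_p}\bigl(\Q\otimes\pi_{-s}(L_nS^0)^\wedge_p\bigr)=1+q^{-1}f_n(q).
\]
\end{prop}

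\begin{proof}
The limit in~\eqref{eq:fracture} is finite, so it commutes with
rationalization. By Theorem~\ref{th:main} and Lemma~\ref{le:formal}, we must
find the cohomology of the complex $\bigoplus_JH^*(\fl_J)$, in which the term
for $J$ is shifted up by $|J|-1$ and the differential is the alternating sum of
the restriction maps. We add a copy of $\Q_p$ in degree $-1$ for the empty set,
which removes the unit. Then we dualize and raise degrees by one.

Let $e_j$, of degree $2j-1$, be dual to $z_j$. For a finite set $I$ of positive
integers, write $e_I$ for the corresponding exterior monomial. Block sum makes
$H=\bigoplus_{m\geq0}H_*(\gl_m)\,t^m$ into a graded commutative algebra. Since
the $z_j$ are primitive, $H$ is the subalgebra of
$\Lambda(e_1,e_2,\dots)\otimes\Q_p[t]$ with basis
\[
e_It^m,\qquad m\geq\max I,
\]
where $\max\emptyset=0$. We call $m$ the weight. Sending the $e_j$ to zero makes
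$\Q_p[t]$ an $H$-algebra.

Deleting $m_i$ from $J$ multiplies two adjacent blocks if $i<r$, and applies the
augmentation to the last block if $i=r$. So our complex is the weight $n$ part
of the normalized bar construction for $\Tor^H(\Q_p,\Q_p[t])$, the set $J$
contributing the terms
\[
H_{m_1}\otimes H_{m_2-m_1}\otimes\dots\otimes H_{m_r-m_{r-1}}\otimes t^{n-m_r}.
\]
Since $t$ is not a zero divisor on $H$ or on $\Q_p[t]$,
\[
\Tor^H(\Q_p,\Q_p[t])\cong\Tor^{H/t}(\Q_p,\Q_p).
\]
The augmentation ideal $W$ of $H/t$ has basis $e_It^{\max I}$ with $I$ nonempty.
The product of two such elements is divisible by $t$ in $H$, so $W^2=0$. Hence
the $\Tor$ is the tensor algebra on the suspension of $W$. The weight $m$ part
of this suspension has Poincar\'e series $q^{2m}\prod_{i<m}(1+q^{2i-1})$, so the
weight $n$ part of the tensor algebra has Poincar\'e series $f_n(q)$. Undoing
the shift and restoring the unit gives the result.
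\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}]
Write $\pi_s$ for $\pi_sL_nS^0$. This is a torsion group for $s\neq0$, and
$\Q\otimes\pi_0=\Q$. The ring $\pi_0$ maps to $\pi_0KU_p=\Z_p$, so its image in
$\Q$ is $\Z_{(p)}$. Thus $\pi_0$ is the sum of $\Z_{(p)}$ and a torsion group.

There are exact sequences of $\Z_p$-modules
\[
0\ra\Ext(\Z/p^\infty,\pi_s)\ra\pi_s(L_nS^0)^\wedge_p\ra
\Hom(\Z/p^\infty,\pi_{s-1})\ra0 .
\]
The middle terms have finite rank, by Proposition~\ref{pr:bar}. By the lemma
below, the torsion subgroup of each $\pi_s$ is the sum of a bounded group and a
divisible group. So the left term has rank one for $s=0$ and rank zero
otherwise. The rank of the right term is the number of copies of $\Z/p^\infty$
in $\pi_{s-1}$, and Proposition~\ref{pr:bar} shows that this is $r_{n,1-s}$.

A class is $1$-phantom if and only if it is divisible by all powers of
$p$~\cite[Section~3.2]{CH}. Neither $\Z_{(p)}$ nor a bounded group contains such
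an element other than zero.
\end{proof}

\begin{lemma}
Let $A$ be a $p$-torsion abelian group such that $\Ext(\Z/p^\infty,A)$ has finite
rank over $\Z_p$. Then $A$ is the sum of a bounded group and a divisible group.
\end{lemma}

\begin{proof}
Choose a basic subgroup $B$ of $A$; this is a pure subgroup which is a sum of
cyclic groups, with $A/B$ divisible~\cite{Fu}. The $\Ext$ group surjects onto
$\lim A/p^e=\lim B/p^e$. If $B$ is unbounded, it has a summand
$\bigoplus_i\Z/p^{n_i}$ with the $n_i$ strictly increasing. The sequence
$(p^{\lfloor n_i/2\rfloor})_i$ lies in the completion of this summand. Its
restrictions to infinitely many disjoint infinite sets of indices are linearly
independent over $\Z_p$, which is a contradiction. So $B$ is bounded, and a
bounded pure subgroup is a summand.
\end{proof}

We make no claim that the bounded summands in Theorem~\ref{th:count} are finite.
For the $K(n)$-local sphere, degreewise finite generation is the subject
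of~\cite{OA3}. We do not use that result.

\section{The rational fracture cube}\label{se:cube}

We now prove Theorem~\ref{th:main}. We work with complexes in the derived
$\infty$-category, and $C^*$ of a profinite group always means continuous
cochains.

\subsection{Formal groups}

Let $\MUP$ be $p$-local periodic complex cobordism, and put
$R^j=\pi_0\MUP^{\wedge(j+1)}$. This ring classifies strings of $j$ composable
isomorphisms of formal group laws. It is obtained from $\Z_{(p)}$ by adjoining
countably many variables and inverting $j$ of them. Let $v_i$ be the coefficient
of $x^{p^i}$ in the $p$-series of the first law, so that $v_0=p$. The $v_i$ form
a regular sequence, and the ideals $I_m=(v_0,\dots,v_{m-1})$ are invariant under
isomorphisms of formal group laws.

For a complex $M$ of modules over a ring with a formal group law, put
\[
\Lambda_mM=\holim_e\;M[v_m^{-1}]\otimes\Kos(v_0^e,\dots,v_{m-1}^e),
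\]
where $\Kos$ is the Koszul complex. This is a Bousfield localization which
depends only on the ideals $I_m$ and $I_{m+1}$, and it commutes with restriction
of scalars. So it can be applied to cosimplicial modules over $R^\bullet$. We
write $\Lambda_J=\Lambda_{m_1}\cdots\Lambda_{m_r}$.

\begin{prop}\label{pr:algebra}
There are equivalences of commutative $\Q_p$-algebras
\[
L_0L_JS^0\simeq\Q\otimes\Tot\Lambda_JR^\bullet,
\]
natural in $J$.
\end{prop}

\begin{proof}
Put $Y^\bullet=L_J\MUP^{\wedge(\bullet+1)}$. By the theorem of Hopkins and
Ravenel~\cite[Chapter~8]{Ra}, $L_nS^0$ lies in the thick ideal generated by
$\MUP$. So the fibres of the map from $L_nS^0$ to the tower of partial
totalizations of $L_n\MUP^{\wedge(\bullet+1)}$ form a nilpotent tower. This
property is preserved by exact functors. Hence $\Tot Y^\bullet=L_JS^0$, and the
spectral sequence of $Y^\bullet$ has a horizontal vanishing line on some finite
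page; see~\cite[Sections~3 and~4]{Ma}.

On $\MUP$-modules, $L_{K(m)}$ is given by inverting $v_m$ and completing at
$I_m$~\cite{Ho,HS}. If $v_0,\dots,v_{m-1}$ is a regular sequence on a module
$M$, then $\Lambda_mM$ is the ordinary completion of $M[v_m^{-1}]$. The sequence
is again regular on $\Lambda_mM$, because $\Lambda_m$ commutes with Koszul
complexes. By induction, $Y^\bullet$ is even and
\[
\pi_{2t}Y^\bullet=\Lambda_J(\omega^{t}\otimes R^\bullet),
\]
where $\omega$ is the module of invariant differentials.

The automorphism $[1+p]$ of a formal group law commutes with all isomorphisms,
and so defines a simplicial homotopy on the nerve of the groupoid of formal
group laws. This gives a cosimplicial homotopy between the identity of
$\omega^t\otimes R^\bullet$ and multiplication by $(1+p)^t$. Its components are
linear over ring maps which preserve the ideals $I_m$, so we may apply
$\Lambda_J$ to it. Thus $H^*(\pi_{2t}Y^\bullet)$ is killed by $(1+p)^t-1$.

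It follows that the natural maps of commutative algebras
\[
Y^\bullet\longleftarrow\tau_{\geq0}Y^\bullet\longrightarrow H\pi_0Y^\bullet
\]
are rational isomorphisms on $E_2$ terms. The $E_\rho$ terms for $Y^\bullet$ and
$\tau_{\geq0}Y^\bullet$ agree in internal degrees at least $\rho$. So on some
finite page, all three spectral sequences have only finitely many nonzero groups
in each total degree. Therefore both maps are rational equivalences on
totalizations.
\end{proof}

\subsection{Generic fibres}

We will calculate modulo $p^k$ and keep the errors bounded as $k$ varies.

\begin{defn}
A family of complexes is \dfn{negligible} if it is uniformly bounded below and,
for each $i$, a single power of $p$ kills $H^i$ of every member. A family of
maps is an \dfn{isogeny} if the cones form a negligible family.
\end{defn}

Our families are indexed by $k\geq1$ and by any other data that are allowed to
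vary in the statement. Negligible families are closed under cones, filtered
colimits, sequential homotopy limits and totalizations, and so under
$\Lambda_m$. An isogeny of towers indexed by $k$ becomes an equivalence after we
take the limit and invert $p$.

We use the $v$-topology on perfectoid spaces over $\Q_p$, and we regard generic
fibres of formal schemes as diamonds~\cite{Sch}. Let $\cO_k$ be the sheaf
$\cO^+/p^k$. We need three standard facts.

\begin{enumerate}[\upshape (a)]
\item For affinoid perfectoid $Y=\Spa(B,B^+)$, the map
$B^+/p^k\ra\RG(Y,\cO_k)$ is an isogeny. This is almost
acyclicity~\cite[Section~8]{Sch}.
\item For a quasi-compact and quasi-separated diamond $Y$ and $f\in\cO^+(Y)$,
the map $\RG(Y,\cO_k)[f^{-1}]\ra\RG(\{|f|=1\},\cO_k)$ is an isogeny. A hypercover
reduces this to the affinoid perfectoid case. There it follows from~(a), since
the $p$-completion of $B^+[f^{-1}]$ is almost equal to $\cO^+(\{|f|=1\})$.
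\item Let $\Gal$ be the absolute Galois group of $\Q_p$. Let $D=C^*(\Z_p;\Z_p)$
be the cochains on its quotient given by the cyclotomic $\Z_p$-extension. Each
cohomology group of the cone of $D\ra C^*(\Gal;\cO_{\Cp})$ is killed by a power
of $p$. The same holds for $C^*(\Gal;\cO_{\Cp}(q))$ when $q\neq0$. This is the
integral form of Tate's theorem~\cite{Ta}; see~\cite[Section~4]{BSSW}.
\end{enumerate}

The algebra $D$ is augmented, and its cohomology is exterior on one class of
degree one. The $\cO_k$-cohomology of anything over $\Q_p$ is a $D$-algebra.

By a \dfn{chart} we mean an affine $p$-adic formal scheme which is \'etale over
the formal spectrum of
\[
\Z_p\langle x_0,\dots,x_s,x_{s+1}^{\pm1},\dots,x_d^{\pm1}\rangle/(x_0\cdots x_s-p)
\]
for some $0\leq s\leq d$. The next result is a form of the comparison theorem
of~\cite{BSSW}. We include the proof because we need bounds which do not depend
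on the dimension.

\begin{prop}\label{pr:tate}
Let $\fU$ range over the quasi-compact separated $p$-adic formal schemes covered
by charts, with generic fibre $U$, and let $Q$ range over the profinite sets.
Then
\[
\RG(\fU\times Q,\cO/p^k)\otimes D\ra\RG(U\times Q,\cO_k)
\]
is an isogeny.
\end{prop}

\begin{proof}
Using a \v Cech complex, we may assume that $\fU$ is a chart, with ring $R$. Form
$R_\infty$ from $R\otimes\cO_{\Cp}$ by adjoining compatible $p$-power roots of
the $x_i$, with the product of those for $i\leq s$ equal to a chosen system of
roots of $p$, and completing. Its generic fibre is affinoid perfectoid. It is a
pro-\'etale torsor over $U$ for a group $\Pi$ which is an extension of $\Gal$ by
$\Delta\cong\Z_p(1)^d$; see~\cite[Section~3]{CK}. By~(a), we may replace the
target by the cochains on $\Pi$ with values in the locally constant functions
$Q\ra R_\infty/p^k$.

Decompose $R_\infty/p^k$ according to the exponents of monomials. It is the sum
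of $R/p^k\otimes\cO_{\Cp}$, on which $\Delta$ acts trivially, and of summands on
which $\Delta$ acts by a nontrivial character with values in $\mu_{p^\infty}$.
The $\Delta$-cohomology of these last summands is killed by $\zeta_p-1$, and
hence by $p$.

Since $R/p^k$ is free over $\Z/p^k$, the $q$th $\Delta$-cohomology group of the
first summand is a sum of copies of the Galois module $\cO_{\Cp}(-q)/p^k$. For
$q=0$ it is $R/p^k\otimes\cO_{\Cp}$. The result now follows from~(c) and the
Hochschild--Serre spectral sequence. None of the bounds involves $R$, $d$, $Q$
or $k$.
\end{proof}

Let $X^j$ be the diamond which sends $\Spa(B,B^+)$ to the set of ring maps
$R^j\ra B^+$. It is an inverse limit of products of closed discs and circles,
and its underlying space is spectral. The $X^j$ form the nerve of a groupoid. We
write $\cM$ for the quotient stack, which classifies formal groups over $\cO^+$.

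\begin{cor}\label{co:tate}
The map $R^j/p^k\otimes D\ra\RG(X^j,\cO_k)$ is an isogeny.
\end{cor}

\begin{proof}
Write $R^j$ as the union of its subrings $R_d$ on finitely many of the
variables, and let $X_d$ be the corresponding diamonds.
Proposition~\ref{pr:tate} applies to the $R_d$, uniformly in $d$. So it suffices
to show that $\colim_d\RG(X_d,\cO_k)\ra\RG(X^j,\cO_k)$ is an isogeny.

Cover $X_d$ by adjoining $\Cp$ and all $p$-power roots of the variables. The
terms of the \v Cech nerve are affinoid perfectoid. Their inverse limits over
$d$ form the \v Cech nerve of the corresponding cover of $X^j$. The ring
$\cO^+/p^k$ of such a limit is the colimit of the rings $\cO^+/p^k$, so the
claim follows from~(a).
\end{proof}

\subsection{Completions and neighbourhoods}

Next we express $\Lambda_m$ in terms of open sets. For $a\geq1$ and $b\geq2$,
consider the following quasi-compact open subsets of $X^j$:
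\begin{align*}
A_{m,a}&=\{\,|v_i|^a\leq|p|\text{ for all }i<m\,\},\\
N_{m,b}&=\{\,|v_i|^b\geq|p|\text{ for some }i\leq m\,\}.
\end{align*}
They depend only on $I_m$ and $I_{m+1}$, so they define open substacks of $\cM$.
The sets $A_{m,a}$ increase with $a$ and stay away from the formal groups of
height less than $m$. The sets $N_{m,b}$ decrease with $b$ and close in on the
formal groups of height at most $m$.

A \dfn{system} $M$ assigns a complex $M(V)$ of $\cO^+(V)/p^k$-modules to each
quasi-compact open $V$ in each $X^j$. We require it to be contravariant for
inclusions and simplicial operators, and to satisfy Mayer--Vietoris. The basic
example is $M(V)=\RG(V,\cO_k)$. If $M$ is a system, then so are $\Lambda_mM$,
defined objectwise, and
\[
(\Theta_mM)(V)=\holim_a\colim_bM(V\cap A_{m,a}\cap N_{m,b}).
\]
We write $\Theta_J=\Theta_{m_1}\cdots\Theta_{m_r}$. The following comparison is
in the spirit of Bhatt's quantitative form of the Riemann extension
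theorem~\cite{Bh}.

\begin{prop}\label{pr:theta}
For a uniformly bounded below family of systems $M$, there are natural isogenies
\[
\Lambda_mM\ra\Lambda_m'M\leftarrow\Theta_mM,
\]
compatible with the maps from $M$.
\end{prop}

\begin{proof}
Put
\[
M_a=M(V\cap A_{m,a}),\qquad M_a'=\colim_bM(V\cap A_{m,a}\cap N_{m,b}),
\]
and define $(\Lambda_m'M)(V)=\holim_a\Lambda_mM_a'$. On $A_{m,a}$ we have
$v_i^{ak}=0$ in $\cO^+/p^k$ for $i<m$. So on $M_a$ and $M_a'$, the functor
$\Lambda_m$ simply inverts $v_m$. For $b>a$, the set $N_{m,b}$ is defined within
$A_{m,a}$ by the inequality $|v_m|^b\geq|p|$. It suffices to prove three claims.

First, $M_a[v_m^{-1}]\ra M_a'[v_m^{-1}]$ is an equivalence. Indeed, by
Mayer--Vietoris, the fibre of $M_a\ra M(V\cap A_{m,a}\cap N_{m,b})$ is built from
values of $M$ on open sets where $|v_m|^b\leq|p|$. On these $v_m^{bk}$ acts as
zero.

Second, $M_a'\ra M_a'[v_m^{-1}]$ is an isogeny. Its cone is the colimit over $e$
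and $b$ of the complexes $M(V\cap A_{m,a}\cap N_{m,b})\otimes\Kos(v_m^e)$. For
$b>\max(a,e)$, the function $v_m^e$ divides $p$ in $\cO^+$ on this open set, so
$p$ kills the cohomology.

Third, $\Lambda_mM(V)\ra\holim_a\Lambda_mM_a$ is an isogeny. If $E_a$ is the
fibre of $M(V)\ra M_a$, then the fibre of this map is
\[
\holim_e\holim_aE_a[v_m^{-1}]\otimes\Kos(v_1^e,\dots,v_{m-1}^e).
\]
The complement of $A_{m,a}$ is contained in the union of the sets
$\{|v_i|^a\geq|p|\}$ for $0<i<m$. By Mayer--Vietoris, $E_a$ is built from fewer
than $2^m$ values of $M$, each on an open subset of one of these sets. When
$a\geq e$, some $v_i^e$ divides $p$ on each such subset. So for $a\geq e$ the
terms of the limit have cohomology killed by a power of $p$ depending only on
$m$.
\end{proof}

For an open substack $V\subseteq\cM$, put $\Phi(V)=\RG(V,\cO_k)$. For an open
substack $U$, put $\Phi_U(V)=\Phi(V\cap U)$. We define $\Theta_m$ on such
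presheaves by the same formula as before. Filtered colimits commute with
totalizations of uniformly bounded below complexes. So
Corollary~\ref{co:tate} and Proposition~\ref{pr:theta} give a zigzag of
isogenies, natural in $J$ and $k$:
\begin{equation}\label{eq:zigzag}
\Tot\Lambda_J(R^\bullet/p^k)\otimes D\ra\;\cdot\;\leftarrow(\Theta_J\Phi)(\cM).
\end{equation}

Let $\cM_n=\bigcup_a\bigl(A_{n,a}\cap\{|v_n|=1\}\bigr)$ be the open substack of
formal groups of height exactly $n$.

\begin{lemma}\label{le:top}
For quasi-compact open $V\subseteq\cM$, the restriction map
$(\Theta_n\Phi)(V)\ra\Phi(V\cap\cM_n)$ is an isogeny.
\end{lemma}

\begin{proof}
Take $M=\RG(-,\cO_k)$ and work on $X^j$. By the first two claims in the last
proof, $M_a'\ra M_a'[v_n^{-1}]\simeq M_a[v_n^{-1}]$ is an isogeny. By~(b), so is
the map from there to $M(V\cap A_{n,a}\cap\{|v_n|=1\})$. Now take the limit over
$a$ and totalize.
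\end{proof}

\subsection{Canonical subgroups}

Let $F$ be a formal group law over $\cO_C$, where $C$ is a complete
algebraically closed extension of $\Q_p$. For $\rho<1$, the $p^l$-torsion points
of $F$ with $|x|\leq\rho$ form a finite group, which does not depend on the
coordinate.

\begin{defn}
If this group is isomorphic to $(\Z/p^l)^m$ for some $\rho$, we call it the
\dfn{canonical subgroup} $C_{m,l}$ of $F$.
\end{defn}

These groups are nested as $\rho$ varies. So $C_{m,l}$ is unique, and
$C_{m,l}\subseteq C_{m',l}$ when $m<m'$ and both exist. If $C_{m,l+1}$ exists,
then so does $C_{m,l}$, and multiplication by $p$ identifies $C_{m,l+1}/p^l$
with it. If $F$ has height $m$, then $C_{m,l}$ consists of all the $p^l$-torsion
points.

Let $U_{m,l}\subseteq\cM$ be the set of points whose rank one generalization has
a canonical subgroup $C_{m,l}$. At such a point we can choose $\rho\in p^\Q$ so
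that no torsion point of order dividing $p^l$ has $|x|=\rho$. Then the term of
degree $p^{ml}$ in $[p^l](x)$ strictly dominates the others on the circle of
radius $\rho$. This is a finite set of strict inequalities, so it persists in a
neighbourhood. There Weierstrass preparation gives a finite group scheme of rank
$p^{ml}$, which is \'etale since the characteristic is zero. Hence $U_{m,l}$ is
open, and $C_{m,l}$ is a local system of free $\Z/p^l$-modules on it.

The rank one generalization of any point of $\bigcap_b(A_{m,a}\cap N_{m,b})$ has
height $m$. By compactness of the constructible topology on $X^0$, it follows
that
\begin{equation}\label{eq:large}
A_{m,a}\cap N_{m,b}\subseteq U_{m,l}\quad\text{when $b$ is large compared with
$a$ and $l$.}
\end{equation}

Put $U_{J,l}=\bigcap_{m\in J}U_{m,l}$, and let $P_{J,l}$ be the image of $P_J$ in
$\GL_{m_r}(\Z/p^l)$. The flag of canonical subgroups is classified by a map
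$U_{J,l}\ra BP_{J,l}$. These maps are compatible as $J$ and $l$ vary.
By~\eqref{eq:large}, restriction from $\Theta_J\Phi$ to $\Theta_J\Phi_{U_{J,l}}$
is an equivalence. So we have maps
\[
C^*(P_{J,l};\Z/p^k)\otimes D\ra\Phi(U_{J,l})\ra(\Theta_J\Phi_{U_{J,l}})(\cM)
\simeq(\Theta_J\Phi)(\cM).
\]
Taking the colimit over $l$, we obtain a map
\[
\kappa_J\colon C^*(P_J;\Z/p^k)\otimes D\ra(\Theta_J\Phi)(\cM),
\]
natural in $J$ and $k$.

\begin{prop}\label{pr:kappa}
For each $J$, the map $\kappa_J$ is an isogeny.
\end{prop}

This is proved in the two remaining subsections.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Combine $\kappa_J$ with~\eqref{eq:zigzag}, take the limit over $k$, and invert
$p$. Since $D$ is a perfect complex, this gives equivalences
\[
\bigl(\Q\otimes\Tot\Lambda_JR^\bullet\bigr)\otimes_{\Z_p}D\simeq
C^*(P_J;\Q_p)\otimes_{\Z_p}D,
\]
natural in $J$. The functors $\Lambda_m$, $\Lambda_m'$ and $\Theta_m$ are lax
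symmetric monoidal, and so these are equivalences of commutative $D$-algebras.
Now change base along the augmentation $D\ra\Z_p$ and apply
Proposition~\ref{pr:algebra}.
\end{proof}

\subsection{The Hodge--Tate map}

From now on we fix $J$, and we put $n=m_r$ and $G=\GL_n(\Z_p)$. Let $\Omega$ be
Drinfeld's space, the complement in $\mathbb P^{n-1}_{\Q_p}$ of the rational
hyperplanes.

If $F$ has height $n$ over $\cO_C$, then $\Hom(F,\widehat{\mathbb G}_m)$ is free
of rank $n$ over $\Z_p$, and is dual to the Tate module of $F$ up to a twist.
The Hodge--Tate map
\[
\alpha\colon\Hom(F,\widehat{\mathbb G}_m)\ra\cO_C,\qquad t\mapsto t'(0),
\]
is injective. Together with a basis of the Tate module, it determines a point of
$\Omega$.

By the theorems of Lazard and of Lubin and Tate, $\cM_n$ is the quotient of the
generic fibre of Lubin--Tate space by the extended Morava stabilizer group;
see~\cite{Go}. So the isomorphism between the Lubin--Tate and Drinfeld towers
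takes the following form. It is due to Faltings~\cite{Fal}, Fargues~\cite{FGL}
and Scholze and Weinstein~\cite[Theorem~B and Section~7.2]{SW}; see
also~\cite[Section~3]{BSSW}.

\begin{thm}\label{th:towers}
The Tate module and the Hodge--Tate map define an equivalence of $v$-stacks
$\cM_n\simeq[\Omega/G]$ over $\Q_p$. \qed
\end{thm}

Write $v$ for the valuation on $C$, with $v(p)=1$. The function $v\circ\alpha$
is an additive norm on $\Q_p^n$. Up to translation it is a point of the
Bruhat--Tits building $\cB$ of $\mathrm{PGL}_n(\Q_p)$. There is a basis
$t_1,\dots,t_n$ of $\Hom(F,\widehat{\mathbb G}_m)$ such that
\begin{equation}\label{eq:adapted}
v\Bigl(\alpha\Bigl(\sum c_jt_j\Bigr)\Bigr)=\min_j\,(v(c_j)+\lambda_j),\qquad
0\leq\lambda_1\leq\dots\leq\lambda_n .
\end{equation}
The numbers $h_j=\lambda_{j+1}-\lambda_j$ are the coordinates on the Weyl
chamber $\cB/G$. We compare them with the numbers
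\[
\delta_m=\min(v(v_0),\dots,v(v_m)),
\]
which define the sets $A_{m,a}$ and $N_{m,b}$. Fargues~\cite{Far} has studied
the precise relation between Newton polygons and the building. A coarse
statement is enough for us.

\begin{lemma}\label{le:coarse}
Consider a sequence of formal group laws $F_i$ of height $n$ over rings
$\cO_{C_i}$, with bases as in~\eqref{eq:adapted}. Take limits along an
ultrafilter on the set of indices, and let $1\leq m<n$.
\begin{roenumerate}
\item $\lim\delta_m=0$ if and only if $\lim(h_1+\dots+h_m)=\infty$.
\item Suppose that $\lim\delta_m=0$ and $\lim\delta_{m-1}>0$, and fix $l$. Then
for almost all $i$, the canonical subgroup $C_{m,l}$ of $F_i$ exists, and it is
the annihilator of $t_{m+1},\dots,t_n$.
\end{roenumerate}
\end{lemma}

\begin{proof}
Let $C$ be the quotient of the ring of bounded sequences in $\prod C_i$ by the
sequences whose valuations tend to infinity. This is a complete algebraically
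closed field, and we have a limit map $\prod\cO_{C_i}\ra\cO_C$. Applying it to
coefficients gives a formal group law $F$ over $\cO_C$. Its height $h$ is the
least $m$ with $\lim\delta_m=0$, and $1\leq h\leq n$.

The group scheme $F_i[p^l]$ is defined by the Weierstrass polynomial of
$[p^l](x)$, which is monic of degree $p^{nl}$. Taking limits of these
polynomials and of the structure maps gives a $p$-divisible group $\mathbf G$ of
height $n$ over $\cO_C$. The connected part of $\mathbf G[p^l]$ is the part where
$|x|<1$. It equals $F[p^l]$, because the limit of the Weierstrass factorizations
writes $[p^l]_F(x)$ as the limit polynomial times a unit of $\cO_C[[x]]$.

Use the $t_j$ and the dual bases to identify the homomorphisms, and the
$p^l$-torsion points, of the various $F_i$. They have limits, which are
homomorphisms $\mathbf G\ra\mu_{p^\infty}$ and points of $\mathbf G[p^l]$.
Distinct $p^l$th roots of unity remain distinct in the limit, so the pairing
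between these limits is still perfect. By counting, they are all the points of
$\mathbf G[p^l]$, and the limits of the $t_j$ form a basis of
$\Hom(\mathbf G,\mu_{p^\infty})$.

A homomorphism $\mathbf G\ra\mu_{p^\infty}$ is trivial on the connected part if
and only if its derivative vanishes. Such homomorphisms form a summand of rank
$n-h$, whose annihilator is the connected part. Taking limits
in~\eqref{eq:adapted}, we see that this summand is spanned by the $t_j$ with
$\lim\lambda_j=\infty$. So $\lim\lambda_j$ is finite exactly when $j\leq h$.
Since $h\geq1$, this proves~(i).

In~(ii) we have $h=m$. The $p^l$-torsion points annihilated by
$t_{m+1},\dots,t_n$ then have $\lim|x|<1$, and all the others have $\lim|x|=1$.
For almost all $i$, a single radius $\rho<1$ separates these two finite sets of
points.
\end{proof}

If one of the following statements failed, a sequence of counterexamples would
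contradict the lemma.

\begin{cor}\label{co:coarse}
Let $1\leq m\leq n$, and consider a set of rank one points of $\cM_n$. Then
$\delta_{m-1}$ is bounded away from zero on this set if and only if
$h_1,\dots,h_{m-1}$ are bounded. Suppose that this holds and that $m<n$. Then
$\delta_m$ tends to zero if and only if $h_m$ tends to infinity. Moreover, for
each $l$, the group $C_{m,l}$ exists and is the annihilator of
$t_{m+1},\dots,t_n$ once $h_m$ is large enough. \qed
\end{cor}

\subsection{The building}

We use the standard formal model $\widehat\Omega$ of $\Omega$; see~\cite{Mu}
and~\cite[Sections~4 and~6]{It}. It is separated, is covered by charts, and
carries an action of $G$. Its special fibre is a reduced simple normal crossings
divisor, whose components $Z_w$ are indexed by the vertices $w$ of $\cB$. A set
of components meets if and only if the corresponding vertices span a simplex. In
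that case the intersection is a product of iterated blow-ups of projective
spaces along smooth centres, so its $\cO$-cohomology is $\F_p$, in degree zero.

Let $K$ be a full subcomplex of $\cB$. Let $\fU_K\subseteq\widehat\Omega$ be the
complement of the components $Z_w$ with $w\notin K$, and let $\Omega_K$ be its
generic fibre. The rank one points of $\Omega_K$ are those whose norm lies in
$K$. For finite $K$, let $Z_K$ be the reduced union of the $Z_w$ with $w\in K$.
The Mayer--Vietoris resolution of $\cO_{Z_K}$ gives
\begin{equation}\label{eq:simplicial}
\RG(Z_K,\cO)\simeq C^*(K;\F_p),
\end{equation}
the simplicial cochains on $K$. For the whole building, the corresponding
acyclicity theorem is due to Grosse-Kl\"onne~\cite{GK} and is used
in~\cite{BSSW}.

For integers $a=(a_1,\dots,a_r)$ and $b=(b_1,\dots,b_{r-1})$, with all
$b_i\geq1$, let $K(a,b)\subseteq\cB$ be defined by
\[
h_j\leq a_i\quad(j<m_i,\ i\leq r),\qquad h_{m_i}\geq b_i\quad(i<r).
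\]
This is a finite, full, $G$-stable subcomplex, since it is the preimage of a box
in the Weyl chamber whose faces lie in walls. If the box is nonempty, it has a
least corner, where $h_{m_i}=b_i$ and the other $h_j$ vanish. Let
$G_b\subseteq G$ be the stabilizer of the point of the standard chamber with
these coordinates.

\begin{lemma}\label{le:retract}
If $K(a,b)$ is nonempty, it has an equivariant deformation retraction onto the
orbit $G/G_b$. The groups $G_b$ are open, decrease with $b$, and have
intersection $P_J$. If all $b_i\geq l$, the image of $G_b$ modulo $p^l$ is
$P_{J,l}$.
\end{lemma}

\begin{proof}
The standard chamber is a strict fundamental domain for the action of $G$ on
$\cB$. In terms of the basis $t_j$, the stabilizer of a point of the chamber
consists of the matrices with $v(g_{ij})\geq\lambda_j-\lambda_i$ for $i<j$. So
the stabilizer can only grow when the $h_j$ decrease. Therefore the linear
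contraction of the box to its least corner extends to an equivariant homotopy on
$K(a,b)$.

The other statements follow from the description of the stabilizers. Note that
the flag in the Tate module fixed by $\bigcap G_b$ consists of the annihilators
of $t_{m_i+1},\dots,t_n$.
\end{proof}

For a diagram indexed by $(a,b)$, write
\[
\LL=\holim_{a_1}\colim_{b_1}\cdots\holim_{a_{r-1}}\colim_{b_{r-1}}\holim_{a_r}.
\]
We say that something holds \dfn{eventually} if it holds whenever each of
$b_1,a_2,b_2,\dots,a_r$ is large enough compared with the preceding indices. For
example, $K(a,b)$ is eventually nonempty.

The functor $\LL$ preserves isogenies and kills a diagram which is eventually
zero. It also inverts the structure map from the value at $(a+1,b-1)$ to the
value at $(a,b)$, where every index is shifted. By Lemma~\ref{le:retract} and
continuity of group cohomology,
\begin{equation}\label{eq:parabolic}
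\LL\,C^*(G_b;\Z/p^k)\simeq C^*(P_J;\Z/p^k).
\end{equation}

Put $\Psi_k(a,b)=\Tot\RG(\fU_{K(a,b)}\times G^\bullet,\cO/p^k)$. The equivariant
locally constant map $\fU_{K(a,b)}\ra\pi_0K(a,b)\ra G/G_b$ induces a map
$C^*(G_b;\Z/p^k)\ra\Psi_k(a,b)$.

\begin{lemma}\label{le:coherent}
The map $\LL\,C^*(G_b;\Z/p^k)\ra\LL\,\Psi_k$ is an equivalence.
\end{lemma}

\begin{proof}
By the exact sequences relating different values of $k$, we may assume that
$k=1$. Let $E(a,b)$ be the cone of $C^*(G_b;\F_p)\ra\Psi_1(a,b)$. Let $E'(a,b)$
be the cone of
\[
C^*(G_b;\F_p)\ra\Tot\RG(Z_{K(a,b)}\times G^\bullet,\cO).
\]
By~\eqref{eq:simplicial} and Lemma~\ref{le:retract}, $E'$ is eventually zero.

Each $h_j$ changes by at most one along an edge of $\cB$. So $K(a+1,b-1)$
contains $K(a,b)$ and all the vertices adjacent to it. This gives equivariant
inclusions
\[
\fU_{K(a,b)}\otimes\F_p\subseteq Z_{K(a,b)}\subseteq\fU_{K(a+1,b-1)}\otimes\F_p .
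\]
Thus the structure map $E(a+1,b-1)\ra E(a,b)$ factors naturally through
$E'(a,b)$. After applying $\LL$, this map is both an equivalence and zero. Hence
$\LL E=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:kappa}]
By Lemma~\ref{le:top}, restriction is an isogeny
\[
(\Theta_J\Phi)(\cM)\ra(\Theta_{m_1}\cdots\Theta_{m_{r-1}}\Phi_{\cM_n})(\cM).
\]
We rewrite the target using Theorem~\ref{th:towers}. Let $A'_{m,a}$ and
$N'_{m,b}$ be the open substacks $[\Omega_K/G]$ of $\cM_n$ for the subcomplexes
$\{h_1,\dots,h_{m-1}\leq a\}$ and $\{h_m\geq b\}$.

By Corollary~\ref{co:coarse}, the sequences $A_{m,a}\cap\cM_n$ and $A'_{m,a}$
are cofinal in one another. For $m<n$, so are the sequences $N_{m,b}$ and
$N'_{m,b}$, after intersection with any fixed $A_{m,a}\cap\cM_n$. It is enough
to check this on rank one points. Indeed, each of these sets is closed under
generalization, and if it contains the rank one generalization of a point, then
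the next larger set in its sequence contains the point.

So in each $\Theta_m$ we may replace first $N$ by $N'$, and then $A$ by $A'$.
Since $\cM_n$ is the increasing union of the $A'_{n,a}$, we obtain an isogeny
\[
\gamma\colon(\Theta_J\Phi)(\cM)\ra\LL\,\Phi\bigl([\Omega_{K(a,b)}/G]\bigr).
\]

On the other hand, consider the composite
\[
\beta\colon C^*(P_J;\Z/p^k)\otimes D\simeq\LL\,C^*(G_b;\Z/p^k)\otimes D\ra
\LL\,\Psi_k\otimes D\ra\LL\,\Phi\bigl([\Omega_{K(a,b)}/G]\bigr).
\]
It begins with~\eqref{eq:parabolic}, and its next map is an equivalence by
Lemma~\ref{le:coherent}. The last map is an isogeny by
Proposition~\ref{pr:tate}, applied to $\fU_{K(a,b)}$ and the profinite sets
$G^j$. So $\beta$ is an isogeny.

Every cohomology class of the source comes from $P_{J,l}$ for some $l$. Fix $l$.
By Corollary~\ref{co:coarse} and Lemma~\ref{le:retract}, the flag of canonical
subgroups of level $l$ on $[\Omega_{K(a,b)}/G]$ eventually exists, and is
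eventually the flag classified by
\[
[\Omega_{K(a,b)}/G]\ra BG_b\ra BP_{J,l}.
\]
Here it suffices to compare the two flags at rank one points, since both are
locally constant. It follows that $\gamma\kappa_J$ and $\beta$ agree on
cohomology. Whether a map of uniformly bounded below complexes is an isogeny
depends only on its effect on cohomology. So $\gamma\kappa_J$ is an isogeny, and
therefore $\kappa_J$ is an isogeny.
\end{proof}

\end{document}
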